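\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\rl}{{\mathbb{R}}}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\wh}{\widehat}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Analytic discs in polynomial hulls of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the polynomial hull of every closed surface of class $C^2$ in $\mathbb C^2$ contains
analytic discs, with no assumption on its complex points. The same holds for Lagrangian inclusions and
for rationally convex topological surfaces. Consequently, three is the least dimension in which a smooth
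closed surface can have a hull without analytic structure.
\end{abstract}

\maketitle

\section{Introduction}

Polynomials in two functions are never dense in the continuous functions on a closed surface. The
subject of this paper is the reason for this failure. In dimension one the reason is plain. If $f$ embeds
the circle in $\cx$, then every limit of polynomials in $f$ extends holomorphically to the domain bounded by the
curve $f(S^1)$. The closure of this domain is the polynomial hull of the curve, where for a compact
set $X\subset\cx^n$ the {\it polynomial hull} is
$$
\wh X=\{Z\in\cx^n : |P(Z)|\le \max_X|P| \text{ for all polynomials } P\}.
$$
A closed surface in $\cx^2$ also differs from its hull, see \cite[Cor.~2.3.5]{St}. The proof of this fact is
topological, however, and it exhibits no {\it analytic disc}, that is, no image of a nonconstant
holomorphic map of the unit disc. It has been known since the work of Stolzenberg~\cite{Sto} that a
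nontrivial hull need not contain one.

Call a $C^1$ map $f$ {\it somewhere injective} if there is a point $s$ such that $df(s)$ is injective and
$f^{-1}(f(s))=\{s\}$. Recall that a compact set $X$ is {\it rationally convex} if every point outside $X$ is a
zero of a polynomial that has no zeros on $X$. We prove the following.

\begin{theorem}\label{t.main}
Let $S$ be a compact surface without boundary, orientable or not, let $f:S\to\cx^2$ be a continuous map,
and put $X=f(S)$. Assume that one of the following conditions holds:
\begin{itemize}
\item[(i)] $f$ is of class $C^2$ and is somewhere injective;
\item[(ii)] $f$ is injective and $X$ is rationally convex.
\end{itemize}
Then $\wh X\setminus X$ contains an analytic disc. Moreover, the union of the analytic discs in
$\wh X\setminus X$ has positive three-dimensional Hausdorff measure.
\end{theorem}

Izzo and Stout~\cite{IS} embedded every compact surface smoothly in $\cx^3$ in such a way that its hull is
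nontrivial and contains no analytic disc. They asked for the least dimension in which this can be done for
all manifolds of a given dimension. Gupta and Shafikov~\cite{GS} point out that, unlike the problem of
polynomially convex embeddings, this problem comes with no topological bound excluding $n$-manifolds in $\cx^n$.
Theorem~\ref{t.main} settles it for surfaces: the answer is three for every closed surface.

Condition (i) also covers the {\it Lagrangian inclusions} of Givental~\cite{Giv}, which are Lagrangian
immersions except for finitely many open Whitney umbrellas. Shafikov and Sukhov~\cite{SS2} used these
maps to show that on every closed surface, other than the sphere and the projective plane, the rational
combinations of two suitable smooth functions are dense in the continuous functions. The next statement shows
that for any such pair there is an analytic obstruction to replacing rational functions by polynomials.

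\begin{cor}\label{c.alg}
Let $f_1,f_2$ be continuous functions that separate the points of a closed surface $S$. Suppose that they are
of class $C^2$, or that the rational functions of $f_1,f_2$ without poles on $S$ are dense in $C(S)$. Then
the maximal ideal space of the uniform algebra generated by $f_1$ and $f_2$ contains an analytic disc.
\end{cor}

In general the discs cannot be required to have boundary in $X$. Indeed, Dimitroglou Rizell and
Lawrence~\cite{DL} constructed smooth rationally convex closed surfaces in $\cx^2$ to which no compact
Riemann surface is attached. Nor does the theorem follow from homology alone: in Proposition~\ref{p.ex} we
construct a compact subset of $\cx^2$ with nonzero second \v Cech cohomology whose hull contains no analytic
disc. We do not know whether rational convexity can be omitted from (ii). The corresponding problem for
$n$-manifolds in $\cx^n$, $n\ge3$, is also left open.

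The proof rests on the observation that certain slices of the hull by complex curves contain planar
continua, which can be approximated by curves depending continuously on the slice. This is prepared in
Section~2. In Section~3 we use such curves to close up a small cap of $X$ to a sphere that lies close to
$\wh X$ and is contained in a strictly pseudoconvex boundary. We have no control over most of this
sphere, but the discs that fill it have bounded area near the cap, and this allows passage to a limit. In
Section~4 we treat rationally convex sets by solving Riemann--Hilbert problems in a family of algebraic
curves that link $X$. The proof of Theorem~\ref{t.main} is completed in Section~5.

Discs in the hull were previously obtained under assumptions on the tangent planes or on the position of
the surface. Bishop~\cite{Bi2} found them near elliptic complex points. Gromov~\cite{Gr} attached a disc to
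every closed Lagrangian submanifold of $\cx^n$, and Alexander~\cite{Al2} adapted his method to totally real
submanifolds. Immersions with double points are treated in~\cite{SS1}. Spheres in pseudoconvex boundaries were
filled with discs by Bedford and Gaveau~\cite{BG}, Eliashberg~\cite{El}, Bedford and Klingenberg~\cite{BK} and
Kruzhilin~\cite{Kr}. Shcherbina~\cite{Sh} did the same for continuous graphs, see also~\cite{NRS}. We
use the filling theorem for spheres, as well as the results of \v Snirel'man~\cite{Sn},
Forstneri\v c~\cite{Fo} and Slodkowski~\cite{Sl} on sets fibred over the circle. The use of linking numbers
in the study of hulls is due to Alexander~\cite{Al1}. The idea of filling auxiliary spheres and passing to
a limit appears, for tori in the unit sphere, in the work of Duval and Gayet~\cite{DG}.

\section{Hulls and linking}

Homology is taken with coefficients in $\mathbb Z_2$. We write $\Hm^3$ for the three-dimensional Hausdorff
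outer measure, and $\D(E)$ for the union of all analytic discs contained in a set $E$. Let $X\subset\cx^2$ be
compact and let $Y=\wh X$. The following facts are standard.

\begin{itemize}
\item[(a)] There is a smooth plurisubharmonic exhaustion function $\rho\ge0$ on $\cx^2$ that vanishes exactly on $Y$
and is strictly plurisubharmonic off $Y$, see \cite[Thm.~1.3.8]{St}. The letter $\rho$ will always denote
such a function. Its sublevel sets are Runge in $\cx^2$.
\item[(b)] If $V$ is a Stein open subset of a Stein surface $M$ and is Runge in $M$, then $H_2(V)\to H_2(M)$ is
injective~\cite{AN}. Hence $H_2(\{\rho<\eta\})=0$ for $\eta>0$, and $H_1(\cx^2\setminus Y)=0$ by Alexander duality.
\item[(c)] Let $U$ be open and let $\ell$ be pluriharmonic on a ball that contains $Y\cap\overline U$. Then the
maximum of $\ell$ over $Y\cap\overline U$ is attained on $(X\cap\overline U)\cup(Y\cap\partial U)$. This is
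Rossi's local maximum principle, see \cite[\S2.1]{St}.
\item[(d)] Let $P$ be a polynomial. If $E\cap\{P=t\}$ contains a continuum with more than one point for all $t$ in
a nonempty open set, then $\Hm^3(E)>0$. This follows from Eilenberg's inequality \cite[2.10.25]{Fe}.
\end{itemize}

Suppose that $X$ is a $C^2$ surface near a point $p\in X$. A {\it meridian} at $p$ is the boundary of a small disc
that meets $X$ only at $p$, and does so transversely. We say that $X$ is {\it essential at $p$} if it is a
$C^2$ surface near $p$ and its meridians there are nonzero in $H_1(\cx^2\setminus X)$. For example, let
$X=f(S)$ be as in Theorem~\ref{t.main}(i), and let $s$ be a point as in the definition of a somewhere injective
map. Then $X$ is essential at $f(s)$, because a meridian has linking number one with the cycle $f_*[S]$.
The first lemma is a form of Alexander's linking argument~\cite{Al1}.

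\begin{lemma}\label{l.link}
Let $\Lambda\subset\cx^2$ be an embedded open analytic disc such that $Y\cap\Lambda$ is compact and $X\cap\Lambda$ is
finite. Then $\Lambda\setminus Y$ is connected. If $X$ is essential at a point $p\in\Lambda$ and is transverse to
$\Lambda$ there, then the component of $Y\cap\Lambda$ containing $p$ contains another point of $X$.
\end{lemma}

\begin{proof}
By the maximum principle, no component of $\Lambda\setminus Y$ is relatively compact in $\Lambda$. This proves the
first claim. If the second claim fails, then $p$ lies in a smoothly bounded domain $\Lambda'\Subset\Lambda$ whose boundary
avoids $Y$ and which contains no other point of $X$. The cycle $\partial\Lambda'$ is homologous in
$\cx^2\setminus X$ to a meridian at $p$. By (b) it bounds in $\cx^2\setminus Y$, which is a contradiction.
\end{proof}

The second lemma turns the connectedness of slices into a statement about homotopy.

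\begin{lemma}\label{l.paths}
Let $J$ be a compact interval or a circle, and let $K\subset J\times\cx$ be a compact set whose fibres $K_t\subset\cx$
have connected complements. Let $p_1,p_2:J\to\cx$ be continuous functions such that $p_1(t)$ and $p_2(t)$ lie
in the same component of $K_t$ for every $t$. If $J$ is an interval, assume that $p_1=p_2$ at its
endpoints. Then the graphs of $p_1$ and $p_2$ are homotopic in every neighbourhood $N$ of $K$, with fixed endpoints if
$J$ is an interval.
\end{lemma}

\begin{proof}
Each $K_t$ has a basis of neighbourhoods that are finite unions of disjoint Jordan domains. By compactness,
we can therefore divide $J$ into intervals $J_i$ and find such unions $V_i$ with
$$
K\cap(J_i\times\cx)\subset J_i\times V_i\subset N .
$$
If $t$ is the common endpoint of $J_i$ and $J_{i+1}$, join $p_1(t)$ to $p_2(t)$ by a path in $V_i\cap V_{i+1}$. At an
endpoint of $J$ take the constant path. The two graphs over $J_i$ and the paths over the endpoints of $J_i$ form a
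loop in the product of $J_i$ with one component of $V_i$. This product is contractible, and the resulting
contractions fit together to give the required homotopy.
\end{proof}

\section{Analytic discs near a peak point}

The goal of this section is the following result. With $W=\varnothing$ it already gives
Theorem~\ref{t.main} for embedded surfaces of class $C^2$.

\begin{prop}\label{p.peak}
Let $X\subset\cx^2$ be compact and let $W\subset X$ be closed. Suppose that $X$ is essential at every point of
$X\setminus W$ and that $X\not\subset\wh W$. Then $\Hm^3\bigl(\D(\wh X\setminus X)\bigr)>0$.
\end{prop}

The discs will be obtained from the filling theorem, which we use in the following form.

\begin{theorem}[\cite{BK}, \cite{Kr}; see also \cite{El}]\label{t.bk}
Let $\Omega\subset\cx^2$ be a smoothly bounded, strictly pseudoconvex, bounded domain, and let $\Sigma\subset\partial\Omega$ be a
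smoothly embedded $2$-sphere. After an arbitrarily $C^2$-small perturbation in $\partial\Omega$, the sphere $\Sigma$
bounds a $3$-ball in $\overline\Omega$ whose interior is foliated by analytic discs with boundary in $\Sigma$.
With finitely many exceptions, these discs are smoothly embedded up to the boundary.
\end{theorem}

Put $Y=\wh X$. The proof of Proposition~\ref{p.peak} has four steps. We first find a point of $X$ near which $Y$
lies on one side of a convex hypersurface containing $X$. Next we extend a cap of $X$ around this point to a
sequence of spheres that approach $Y$. We then bound, near the cap, the areas of the discs filling these spheres.
Finally we pass to the limit.

\medskip

\noindent{\it Step 1: the peak point.}
There is a polynomial $F_0$ with $\max_W|F_0|<\max_X|F_0|$; if $W$ is empty, take $F_0=1$. For small $\alpha>0$ the function
$\log|F_0(Z)|+\alpha|Z|^2$ attains its maximum over $X$ at a point $p\notin W$. Multiplying $F_0$ by the exponential
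of an affine function, we obtain an entire function $F$ with $F(p)=1$ and
\begin{equation}\label{e.peak}
\log|F(Z)|+\alpha|Z-p|^2\le0
\end{equation}
for $Z\in X$. In particular, the restriction of $\log|F|$ to $X$ has a nondegenerate maximum at $p$. This maximum can
be moved to any nearby point $p'\in X$ by multiplying $F$ by $e^\lambda$, where $\lambda$ is a small affine function.
Inequality~\eqref{e.peak} then persists with $p'$ in place of $p$ and with a smaller $\alpha$. Only the derivative of
$\re\lambda$ along $T_{p'}X$ is prescribed here, so we can also arrange that $dF(p')\ne0$. By the maximum principle, no
neighbourhood of $p$ in $X$ is a complex curve. We may therefore assume that $X$ is totally real at $p$ and that
$dF(p)\neq0$. Since the left side of~\eqref{e.peak} is plurisubharmonic, the inequality holds on $Y$.

Choose holomorphic coordinates $z=x+iy$, $w=u+iv$, centred at $p$ and ranging over a bidisc, such that $z=\log F$.
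The totally real plane $T_pX$ lies in $\{x=0\}$, so $w$ can be chosen with $T_pX=\{x=v=0\}$. After shrinking the
bidisc, $X$ is given in it by
$$
x=\psi(y,u),\qquad v=\chi(y,u),
$$
where $\psi$ and $\chi$ are $C^2$ functions vanishing at the origin together with their gradients, and the Hessian of
$\psi$ is negative definite. By~\eqref{e.peak}, the set $Y_\e=Y\cap\{|F|\ge e^{-\e}\}$ lies within distance
$O(\sqrt\e)$ of $p$. From now on we work in these coordinates. We claim that for small $\e>0$,
\begin{equation}\label{e.cyl}
Y_\e\subset G\times\rl_v,\qquad\text{where }\ G=\{(x,y,u): -\e\le x\le\psi(y,u)\}.
\end{equation}
Indeed, fix a small $\e_0>0$. For $s\in\rl^2$ consider the linear function
$\ell=x-\nabla\psi(s)\cdot(y,u)$. If $s$ is small enough, then $\ell<0=\ell(p)$ on $Y\cap\{x=-\e_0\}$. By (c) and the
concavity of $\psi$,
$$
\max_{Y_{\e_0}}\ell=\max_{X\cap Y_{\e_0}}\ell\le\psi(s)-\nabla\psi(s)\cdot s .
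$$
Hence $x\le\psi(s)$ at every point of $Y_{\e_0}$ with $(y,u)=s$. This proves~\eqref{e.cyl} when $\e$ is much smaller
than $\e_0$.

Fix such an $\e$, and fix $R>0$ with $|v|<R$ on $Y_\e$. We may assume that $G\times[-2R,2R]$ lies in the coordinate
bidisc. Note that $G$ is a compact convex body and that $X\cap Y_\e\subset\partial G\times\rl$.

\medskip

\noindent{\it Step 2: the spheres.}
Consider the circle $c=X\cap\{x=-\e\}$. Its projection to the $y$-axis is an interval $J$, and $c$ is the union of
the graphs $w=p_1(y)$ and $w=p_2(y)$ of two continuous functions on $J$ that agree exactly at the endpoints. If $y$ is an interior
point of $J$, then the disc $\{z=-\e+iy\}$ meets $X$ only at $p_1(y)$ and $p_2(y)$. The intersections are
transverse, since $\psi_u\ne0$ there. By Lemma~\ref{l.link}, the set $K=Y\cap\{x=-\e\}$ and the functions $p_1,p_2$
satisfy the hypotheses of Lemma~\ref{l.paths}. Thus $c$ is contractible in every neighbourhood of $K$ in the hyperplane
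$\{x=-\e\}$. Compose the contraction with the nearest point projection onto the convex set
$(G\cap\{x=-\e\})\times\rl$, which by~\eqref{e.cyl} fixes $K$. We conclude that
\begin{equation}\label{e.null}
c \text{ is contractible in every neighbourhood of } K \text{ in } (G\cap\{x=-\e\})\times\rl\subset\partial G\times\rl .
\end{equation}

Let $r_k(x,y,u)$ be obtained by mollifying the convex function $\max\{x-\psi,\,-x-\e\}$ at the scale $1/k$ and adding
$(x^2+y^2+u^2)/k$. The smoothly bounded convex bodies $G_k=\{r_k\le0\}$ converge to $G$. Moreover, $r_k\to x-\psi$
in the $C^2$ sense near $\partial G\cap\{x>-\e\}$ and near $G\cap\{x>-\e/2\}$. Each $r_k$ is strictly convex in three real
variables, and hence strictly plurisubharmonic. Put
$$
\Omega_k=\{r_k+\theta(v)<0\},
$$
where $\theta\ge0$ is a smooth convex function that vanishes on $[-R,R]$ and is large at $\pm2R$. For large $k$ this is a smoothly
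bounded strictly pseudoconvex domain in the coordinate bidisc. Its boundary contains $\partial G_k\times[-R,R]$.

Choose smooth functions $\chi_k\to\chi$ in $C^2$. Let $\Delta_k\subset\partial\Omega_k$ be the graph of $\chi_k(y,u)$
over the disc $\partial G_k\cap\{x\ge-\e/2\}$. Radial projection from an interior point of $G$ gives homeomorphisms
$\partial G\to\partial G_k$ that converge uniformly to the identity. Apply them, leaving $v$ unchanged, to the annulus
$X\cap\{-\e\le x\le-3\e/4\}$ and to the contractions in~\eqref{e.null}. The outer boundary of the resulting singular
disc is homotopic to $\partial\Delta_k$ along the graph of $\chi_k$, after a small change of the coordinate $v$. Hence
there are numbers $\eta_k\to0$ such that $\partial\Delta_k$ is contractible in the $3$-manifold
$$
M_k=\bigl(\partial G_k\times(-R,R)\bigr)\cap\{x\le-\e/2\}\cap\{\rho<\eta_k\},
$$
and such that $\rho<\eta_k$ on $\Delta_k$. The curve $\partial\Delta_k$ is embedded in the boundary of $M_k$. By Dehn's
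lemma~\cite{Pa}, it bounds a smooth properly embedded disc in $M_k$. Join this disc to $\Delta_k$, smooth the corner,
and make a sufficiently small perturbation as in Theorem~\ref{t.bk}. We obtain spheres
$\Sigma_k\subset\partial G_k\times(-R,R)$ with the following properties:
\begin{itemize}
\item[(1)] $\rho<\eta_k$ on $\Sigma_k$;
\item[(2)] $\Sigma_k\cap\{x>-\e/3\}$ is a graph over a domain in the $(y,u)$-plane, and these graphs converge to
$X\cap\{x>-\e/3\}$ in the $C^2$ sense;
\item[(3)] $\Sigma_k$ bounds a ball $B_k\subset\overline\Omega_k$ as in Theorem~\ref{t.bk}.
\end{itemize}
By (1) and the maximum principle, $\rho<\eta_k$ on $B_k$. A leaf of $B_k$ that is smoothly embedded up to the
boundary will be called {\it regular}.

\medskip

\noindent{\it Step 3: the area bound.}
We show that there are constants $\delta>0$ and $C$ such that
\begin{equation}\label{e.area}
\operatorname{area}\bigl(L\cap\{x>-\delta/2\}\bigr)\le C
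\end{equation}
for all large $k$ and all regular leaves $L$ of $B_k$. The area of $L$ near the rest of $\Sigma_k$ is not controlled.

Let $d^c=i(\overline\partial-\partial)$, and let $\beta_k$ be the restriction of $d^cr_k$ to $\Sigma_k$. The kernel
of $\beta_k$ defines the characteristic foliation of $\Sigma_k$, which is oriented by a choice of orientation of $\Sigma_k$. The function
$r_k$ is subharmonic and negative on $L$, and it vanishes on $\gamma=\partial L$. By the Hopf lemma, $\beta_k$ is
positive on the tangent vectors of $\gamma$. So all characteristic curves cross $\gamma$ transversely and in the same
direction. Since the embedded circle $\gamma$ separates the sphere, {\it each characteristic curve meets $\gamma$ at most
once}. This observation is familiar from the filling method, cf.~\cite{El}.

In the coordinates $(y,u)$ provided by (2), the forms $\beta_k$ converge in $C^1$ to the restriction of $d^c(x-\psi)$ to
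$X$. The latter form equals $dy$ at the origin. Hence there is a square $Q$ centred at the origin, independent of $k$,
such that the characteristic curve through each point of $Q$ reaches the axis $\{u=0\}$ near the origin. Let $\tau_k$ be the value of $y$
at which it does so. The functions $\tau_k$ are uniformly bounded on $Q$, and $\beta_k=a_k\,d\tau_k$ with $a_k$ positive and
uniformly bounded. Let $\gamma_Q$ be the part of $\gamma\cap\{x>-\e/3\}$ that lies over $Q$. By the preceding paragraph,
$\tau_k$ is injective on $\gamma_Q$ and increases along it. Therefore
\begin{equation}\label{e.len}
\int_{\gamma_Q}\beta_k\le C_1,
\end{equation}
where $C_1$ depends neither on $k$ nor on $L$.

Choose $\delta\in(0,\e/4)$ so that $\Sigma_k\cap\{x\ge-\delta\}$ lies over $Q$ for large $k$. Let $\kappa(x)\geq 0$ be a smooth
convex function that vanishes for $x\le-\delta$ and is at least $1$ for $x\ge-\delta/2$. Since $r_k=0$ on $\gamma$,
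Green's formula gives
$$
\int_L\kappa\,dd^cr_k=\int_Lr_k\,dd^c\kappa+\int_\gamma\kappa\,\beta_k .
$$
The first integral on the right is nonpositive, and the second is bounded by~\eqref{e.len}. The function $x-\psi$ is
strictly plurisubharmonic, because $-\psi$ is strictly convex in the variables $y=\im z$ and $u=\re w$. Hence the forms
$dd^cr_k$ are uniformly positive on $\Omega_k\cap\{x\ge-\delta\}$, and~\eqref{e.area} follows.

\medskip

\noindent{\it Step 4: the limit.}
For small $s\in\rl^2$ and small $\sigma>0$, the circle
$$
\mu_{s,\sigma}=\bigl\{(y,u)=s,\ \ (x-\psi(s))^2+(v-\chi(s))^2=\sigma^2\bigr\}
$$
lies in $\{x>-\delta/2\}\setminus X$. By (2), for large $k$ the flat disc bounded by it meets $\Sigma_k=\partial B_k$
transversely in exactly one point. Consequently $\mu_{s,\sigma}$ meets $B_k$. Regular leaves are dense in $B_k$, so after
passing to a subsequence we find regular leaves $L_k$ and points $q_k\in L_k$ converging to a point $q\in\mu_{s,\sigma}$.

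Let $O$ be a small ball centred at $q$ whose closure lies in $\{x>-\delta/2\}\setminus X$. For large $k$ it avoids
$\Sigma_k$, so $L_k\cap O$ is a closed complex curve in $O$. The areas of these curves are bounded by~\eqref{e.area}. By
Bishop's compactness theorem~\cite{Bi1}, a subsequence converges to a complex curve in $O$ passing through $q$. This curve
lies in $Y$, since $\rho<\eta_k$ on $L_k$. Thus every circle $\mu_{s,\sigma}$ meets $\D(Y\setminus X)$. In other words,
the image of $\D(Y\setminus X)$ under the Lipschitz map
$$
(z,w)\mapsto\Bigl(y,\,u,\,\sqrt{(x-\psi)^2+(v-\chi)^2}\Bigr),
$$
defined near $p$, contains an open subset of $\rl^3$. This completes the proof of Proposition~\ref{p.peak}.

\section{Hulls of rationally convex sets}

A rationally convex surface need not have smooth points. Their role is now taken over by algebraic curves in the
complement of the surface. By Alexander duality, the topological assumption below is equivalent to
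$\check H^2(X;\mathbb Z_2)\ne0$.

\begin{prop}\label{p.rat}
Let $X\subset\cx^2$ be a rationally convex compact set with $H_1(\cx^2\setminus X)\ne0$. Then
$\Hm^3\bigl(\D(\wh X\setminus X)\bigr)>0$.
\end{prop}

We use the solution of the nonlinear Riemann--Hilbert problem.

\begin{theorem}[\cite{Sn}, \cite{Fo}]\label{t.rh}
Let $D\subset\cx$ be a disc, and let $\gamma_t$, $t\in\partial D$, be a smooth family of smooth Jordan curves in
$\cx$, each surrounding the origin. Then there is a continuous map $g:\overline D\times S^1\to\cx\setminus\{0\}$,
holomorphic in the first variable on $D$, such that $g(t,\cdot)$ parametrizes $\gamma_t$ for every $t\in\partial D$.
\end{theorem}

Put $Y=\wh X$. We first find a polynomial whose level curves avoid $X$ and cut every neighbourhood of $Y$ in a set that is not
simply connected. We then select one homotopy class of loops that persists in these slices. Finally we apply Theorem~\ref{t.rh} on the
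covering space determined by this class.

\medskip

\noindent{\it Step 1: the curves $H_t$.}
Let $\sigma$ be a smooth loop that is nonzero in $H_1(\cx^2\setminus X)$. By rational convexity and compactness, there are
polynomials $P_1,\dots,P_m$ such that $|P_i|>1$ on $X$ for all $i$, while $\min_i|P_i|<1$ on $\sigma$. Put
$P=P_1\cdots P_m$ and $H_t=\{P=t\}$, and let
$$
V_t=\Bigl\{Z\in\cx^2\setminus H_t:\ \frac1{|P-t|}<1,\quad \frac{|P/P_i|}{|P-t|}<1\ \text{ for } i=1,\dots,m\Bigr\}.
$$
For small $t$ this open set contains $X$. It also avoids $\sigma$: on the set $\{|P-t|>1\}$ the quotient $P/(P-t)$ tends uniformly to $1$
as $t\to0$, and so $\min_i|P_i|\ge1-o(1)$ on $V_t$. Fix a closed disc $D_0$ of regular values of $P$, so close to $0$ that
these two properties hold for all $t\in D_0$. In particular, $H_t\cap X=\varnothing$ for $t\in D_0$. Being an analytic
polyhedron, $V_t$ is Stein and is Runge in the Stein surface $\cx^2\setminus H_t$.

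We claim that for all $t\in D_0$ and $\eta>0$,
\begin{equation}\label{e.ess}
\text{the map }\ H_1\bigl(H_t\cap\{\rho<\eta\}\bigr)\to H_1(H_t)\ \text{ is nonzero}.
\end{equation}
By Alexander duality, the neighbourhood $V_t\cap\{\rho<\eta\}$ of $X$ contains a $2$-cycle $\Gamma$ that has linking number one with
$\sigma$. Since $V_t$ avoids $\sigma$, the class of $\Gamma$ is nonzero in $H_2(V_t)$. By (b) it is nonzero in
$H_2(\cx^2\setminus H_t)$. On the other hand, again by (b), $\Gamma$ bounds a chain in $\{\rho<\eta\}$, which we may take
transverse to $H_t$. This chain meets $H_t$ in a $1$-cycle $\gamma$. Removing a thin tubular neighbourhood of $H_t$ from
the chain shows that $\Gamma$ is homologous in $\cx^2\setminus H_t$ to the normal circle bundle over $\gamma$. If $\gamma$ bounded in
$H_t$, then this circle bundle would bound in $\cx^2\setminus H_t$. Hence $\gamma$ is nonzero in $H_1(H_t)$, which
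proves~\eqref{e.ess}.

\medskip

\noindent{\it Step 2: the class $c$.}
Let $t_0$ be the centre of $D_0$. There are polynomials $a,b$ with $aP_z+bP_w=1$ on $H_{t_0}$. The vector field
$(a\partial_z+b\partial_w)/(aP_z+bP_w)$ is holomorphic near $H_{t_0}$, and the derivative of $P$ along it is $1$. Put
$\Sigma=H_{t_0}\cap\{\rho<2\}$. After shrinking $D_0$, the flow of this field for the complex time $t-t_0$ gives holomorphic embeddings
$$
\Phi_t:\Sigma\to H_t,\qquad t\in D_0 .
$$
They are defined near $\overline\Sigma$, depend holomorphically on $t$, and satisfy $\Phi_t(\Sigma)\supset H_t\cap\{\rho\le1\}$.

For a nontrivial free homotopy class $c$ of loops in $\Sigma$, let $T_c$ be the set of all $t\in D_0$ such that, for every $\eta>0$,
the set $\{\rho\circ\Phi_t<\eta\}\subset\Sigma$ contains a loop in the class $c$. The set $T_c$ is closed, because
$\rho\circ\Phi_t$ depends continuously on $t$ in the uniform norm.

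We show that the sets $T_c$ cover $D_0$. Fix $t\in D_0$, choose regular values $1>\eta_1>\eta_2>\dots\to0$ of $\rho|_{H_t}$, and put
$N_k=H_t\cap\{\rho\le\eta_k\}$. The function $\rho|_{H_t}$ is strictly subharmonic where it is positive. Hence $N_k$ is obtained from
$N_{k+1}$, and $H_t$ from $N_1$, by attaching handles of index at most one. It follows that the fundamental group of a component of
$N_{k+1}$ is a free factor of the fundamental group of the component of $N_k$ containing it, and that it injects into
$\pi_1(H_t)$. Each $N_k$ has finitely many components, and by~\eqref{e.ess} at least one of them is not simply connected. So there is a nested sequence of
components $N'_k\subset N_k$ that are not simply connected. The ranks of the free groups $\pi_1(N'_k)$ are positive and do not
increase. Thus there is $k_0$ such that $\pi_1(N'_{k+1})\to\pi_1(N'_k)$ is an isomorphism for all $k\ge k_0$. A noncontractible loop in
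$N'_{k_0}$ can therefore be deformed within $N'_{k_0}$ into any $N_k$. Its preimage under $\Phi_t$ defines a class $c$ with $t\in T_c$.

There are only countably many classes. By Baire's theorem, some $T_c$ contains a closed disc $\overline D$. We fix $c$ and $D$.

\medskip

\noindent{\it Step 3: the sections.}
Let $\pi:A\to\Sigma$ be the connected covering space that corresponds to the cyclic group generated by a loop in the class $c$. Since
$\pi_1(A)=\mathbb Z$, we may identify $A$ with a domain $\{R_1<|\zeta|<R_2\}$ in $\cx$, where $0\le R_1<R_2\le\infty$. Fix $\eta\in(0,1)$ and put
$$
U_t=\{\zeta\in A:\rho(\Phi_t(\pi(\zeta)))<\eta\},\qquad t\in\partial D .
$$
A loop in the class $c$ lifts to a loop in $A$ that winds around the origin. Hence each $U_t$ contains a smooth Jordan curve surrounding the origin.

Any two such curves are isotopic in $U_t$. Indeed, by the maximum principle $U_t$ contains every relatively compact component of the complement in
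$A$ of the union of the two curves. So both curves lie in one annulus contained in $U_t$. Now a compact subset of $U_t$ is contained in $U_{t'}$
for all $t'$ near $t$. We can therefore divide $\partial D$ into arcs and choose one curve for each arc. Near each division point we pass from one curve
to the next by an isotopy, carried out over a very short interval. This gives a smooth family of Jordan curves $\gamma_t\subset U_t$, $t\in\partial D$,
surrounding the origin.

Let $g$ be given by Theorem~\ref{t.rh}. The maximum principle, applied to $g$ and $1/g$, shows that $g$ takes its values in $A$. For $\vartheta\in S^1$ define
$$
h_{\eta,\vartheta}(t)=\Phi_t\bigl(\pi(g(t,\vartheta))\bigr),\qquad t\in\overline D .
$$
These maps are holomorphic on $D$ and satisfy $P(h_{\eta,\vartheta}(t))=t$. The inequality $\rho\circ h_{\eta,\vartheta}<\eta$ holds on $\partial D$, and hence on
$\overline D$. By Montel's theorem, every sequence of these maps with $\eta\to0$ has a subsequence converging to a holomorphic map $h:D\to Y$ with $P(h(t))=t$. Such
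a map is nonconstant, and its image avoids $X$.

Finally, fix $t\in D$. By continuity the loop $g(t,\cdot)$ winds once around the origin. Thus the loop $\vartheta\mapsto h_{\eta,\vartheta}(t)$, which lies in the
compact set $H_t\cap\{\rho\le1\}$, is not contractible in $\Phi_t(\Sigma)$. Its diameter is therefore bounded below independently of $\eta$. Along a sequence
$\eta\to0$ these loops converge in the Hausdorff metric to a continuum in $H_t$ with more than one point. By the preceding paragraph, this continuum lies in
$\D(Y\setminus X)$. In view of (d), Proposition~\ref{p.rat} is proved.

\medskip

Rational convexity cannot be omitted from Proposition~\ref{p.rat}. In the following example, which is in the spirit of the constructions of
Stolzenberg~\cite{Sto} and Wermer~\cite{We}, $\B$ denotes the unit ball of $\cx^2$.

\begin{prop}\label{p.ex}
There is a compact set $X\subset\partial\B$ with $\check H^2(X;\mathbb Z_2)\ne0$ whose hull $\wh X$ contains no analytic disc.
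\end{prop}

\begin{proof}
We construct polynomials $f_k$, starting with $f_0=2w$, such that the polynomially convex sets
$Y_k=\overline\B\cap\{|\im f_k|\le1\}$ decrease. Suppose that $f_k$ is given. Let $\ell=z$ if $k$ is even and $\ell=w$ if $k$ is odd. Choose disjoint finite sets
$E_+,E_-\subset\cx$, each of which meets every disc of radius $1/(10k+10)$ with centre in the closed unit disc. Put
$$
A_\pm=\overline\B\cap\Bigl(\{\pm\im f_k\ge1\}\cup\{\ell\in E_\pm,\ \pm\im f_k\ge-1/2\}\Bigr).
$$
These two compact sets are disjoint, and their union is polynomially convex. To see this, let $q\in\overline\B\setminus(A_+\cup A_-)$. Let $E$ be the union of those
of the sets $E_\pm$ that do not contain $\ell(q)$. Then $(A_+\cup A_-)\setminus\{\ell\in E\}$ is contained in a set of the form
$$
A'=\overline\B\cap\bigl(\{\im f_k\le a\}\cup\{\im f_k\ge b\}\bigr),\qquad a<\im f_k(q)<b .
$$
By Runge's theorem, some polynomial in $f_k$ equals $1$ at $q$ and is less than $1$ in modulus on $A'$. A high power of it, multiplied by $\prod_{e\in E}(\ell-e)$,
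separates $q$ from $A_+\cup A_-$.

By the Oka--Weil theorem there is a polynomial $f_{k+1}$ with $\pm\im f_{k+1}>1$ on $A_\pm$. Then $Y_{k+1}\subset Y_k$. Suppose that $Y_{k+1}$ contains a
holomorphic section of $\ell$ over a disc of radius $1/(k+1)$. On this section $\im f_k$ is a harmonic function bounded by $1$. It is less than $-1/2$ over
$E_+$ and greater than $1/2$ over $E_-$. This is impossible, because such a function oscillates by less than $1$ on the concentric disc that is ten times smaller.

Every analytic disc contains a section of $z$ or of $w$ over some disc. Hence the polynomially convex set $Y=\bigcap Y_k$ contains no analytic disc, and the same is
true of the hull of $X=Y\cap\partial\B$. For every $k$ we have $\pm\im f_k>1$ at the points $(0,\pm i)$. So every path joining these two points in $\partial\B$
meets all the sets $Y_k$, and hence meets $X$. Thus $X$ disconnects the $3$-sphere, and $\check H^2(X;\mathbb Z_2)\ne0$ by Alexander duality.
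\end{proof}

\section{Analytic discs in hulls of surfaces}

Proposition~\ref{p.peak} does not apply directly to a surface with singularities, since the whole surface may lie in the hull of its singular set. To deal with this we
localize the problem over a disc and use the following theorem of Slodkowski~\cite{Sl}:

\medskip

\noindent{\it
Let $D\subset\cx$ be a disc, and let $W\subset\partial D\times\cx$ be a compact set whose fibres are nonempty, connected, and have connected complements. Then
$\wh W\cap(D\times\cx)$ is a union of graphs of bounded holomorphic functions on $D$.
}

\medskip

The result is a statement that requires smoothness of $X$ only near one complex line.

\begin{prop}\label{p.line}
Let $X\subset\cx^2$ be compact. Suppose that for some disc $D\subset\cx$ the set $X\cap(D\times\cx)$ is the union of the graphs of finitely many $C^2$ functions
$p_1,\dots,p_m$ on $D$. Suppose also that the graph of $p_1$ is disjoint from the other graphs and that $X$ is essential at each of its points. Then
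$\Hm^3\bigl(\D(\wh X\setminus X)\bigr)>0$.
\end{prop}

\begin{proof}
For $z\in D$ let $W_z$ be the component of the fibre $\{w:(z,w)\in\wh X\}$ that contains $p_1(z)$. If $z_k\to z$ in $D$, then every Hausdorff limit of the continua
$W_{z_k}$ is connected and contains $p_1(z)$, and so it lies in $W_z$. Hence $\{(z,w):w\in W_z\}$ is closed in $D\times\cx$. By Lemma~\ref{l.link}, applied to large
vertical discs, each $W_z$ has connected complement and contains $p_i(z)$ for some $i\ge2$. The finitely many closed sets $\{z:p_i(z)\in W_z\}$, $i\ge2$, therefore cover
$D$, and one of them has an interior point. After renumbering and replacing $D$ by a smaller disc, we may assume that $p_2(z)\in W_z$ for all $z\in\overline D$.

Let $W=\{(z,w):z\in\partial D,\ w\in W_z\}$, let $\Delta$ be the union of the graphs of $p_1$ and $p_2$ over $D$, and put $X'=W\cup\Delta$. This is a compact subset of
$\wh X$. By Lemma~\ref{l.paths}, every neighbourhood of $W$ contains a singular annulus joining the two boundary circles of $\Delta$. Together with $\Delta$ it forms a
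$2$-cycle. If a meridian of $\Delta$ bounded a chain in $\cx^2\setminus X'$, we could choose the annulus disjoint from this chain and from the meridian disc. We would then
have two $2$-cycles in $\cx^2$ with odd intersection number. Therefore $X'$ is essential at every point of $\Delta$.

If $X'\not\subset\wh W$, then $\Hm^3(\D(\wh{X'}))>0$ by Proposition~\ref{p.peak}. Otherwise $\wh{X'}=\wh W$, and by Slodkowski's theorem the part of $\wh{X'}$ over
$D$ is a union of analytic discs. By Lemma~\ref{l.link}, each of its fibres contains a continuum joining $p_1(z)$ to $p_2(z)$. So $\Hm^3(\D(\wh{X'}))>0$ in this case as
well, by (d).

It remains to note that $\wh{X'}\subset\wh X\cap(\overline D\times\cx)$, that $\Hm^3(X\cap(\overline D\times\cx))=0$, and that a point of an analytic disc lying outside
the closed set $X$ belongs to a smaller disc that avoids $X$.
\end{proof}

Proposition~\ref{p.line} applies, for instance, to every closed topological surface in $\cx^2$ that is of class $C^2$ outside a closed set of zero area, and in particular to
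every polyhedral one. Indeed, in suitable linear coordinates a generic vertical line through a given smooth piece avoids the exceptional set and is transverse to the surface. We can now
prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{t.main}]
(i) Let $s\in S$ be a point such that $df(s)$ is injective and $f^{-1}(f(s))=\{s\}$. Since $S$ is compact, all points in a neighbourhood $U$ of $s$ have the same two properties,
and $X$ is essential at their images. Choose linear coordinates $(z,w)$ on $\cx^2$ such that $z\circ f$ is a local diffeomorphism at $s$. By Sard's theorem, the set $z(f(U))$
contains a regular value $a$ of $z\circ f$. If $D$ is a small disc centred at $a$, then $(z\circ f)^{-1}(D)$ has finitely many components, and $f$ maps each of them onto the graph
of a $C^2$ function on $D$. One of these components lies in $U$, so its image is disjoint from the other graphs. The assertion now follows from Proposition~\ref{p.line}.

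(ii) The set $X$ is homeomorphic to $S$, so $H_1(\cx^2\setminus X)\cong H^2(S;\mathbb Z_2)\ne0$ by Alexander duality. Hence Proposition~\ref{p.rat} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.alg}]
The map $f=(f_1,f_2)$ is injective, and the maximal ideal space in question is the hull of $X=f(S)$. If $f$ is of class $C^2$, then by the constant rank theorem $df$ has rank two at
some point, and Theorem~\ref{t.main}(i) applies. If the rational functions without poles on $X$ are dense in $C(X)$, then $X$ is rationally convex, see \cite[\S1.2]{St}, and
Theorem~\ref{t.main}(ii) applies.
\end{proof}

\end{document}
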